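\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[mathscr]{eucal}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\BB}{\mathscr B}
\newcommand{\FF}{\mathscr F}
\newcommand{\KK}{\mathscr K}
\newcommand{\PP}{\mathscr P}
\newcommand{\QQ}{\mathscr Q}
\newcommand{\VV}{\mathscr V}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\rbar}{\overline r}
\newcommand{\uom}{\underline\omega}
\newcommand{\maut}{\mu_{\mathrm{aut}}}
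\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\depth}{depth}

\begin{document}
\title{On Deformation Rings of Supercuspidal Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be odd. We determine which two-dimensional potentially crystalline deformation rings for $G_{\Qp}$ of supercuspidal type are Cohen--Macaulay, for every weight $k\ge2$, every conductor and every residual representation. All of them are, apart from one explicit family in which none is. When the residual representation has trivial endomorphisms, this sharpens the Breuil--M\'ezard conjecture: the ring is a free $\OO[[x]]$-module whose rank is the automorphic multiplicity, except that in the exceptional family exactly one more generator is needed. The proof rests on a classification of stable lattices of exact differentials at the supersingular points of the Igusa curve.
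\end{abstract}
\maketitle

\section{Introduction}

Savitt \cite{Sav} settled the conjectures of Conrad, Diamond and Taylor \cite{CDT} by computing the potentially Barsotti--Tate deformation rings of tame type for $G_{\Qp}$. His computation gives the multiplicities predicted by Breuil and M\'ezard \cite{BM}. It also shows that each ring is free over a power series ring, with the predicted multiplicity as its rank. The statement about multiplicities is now known for all weights and types. Here we take up the stronger statement, for all weights and all supercuspidal types.

Let $p$ be an odd prime. Let $E/\Qp$ be a finite extension, which we enlarge whenever convenient, with integers $\OO$, uniformizer $\varpi$ and residue field $\F$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$, its reduction is $\omega$, and $\omega_2$ is a fundamental character of niveau two. Fix a continuous representation $\rhobar:G_{\Qp}\to\GL_2(\F)$, an integer $k\ge2$, an inertial type $\tau:I_p\to\GL_2(E)$, and a lift $\psi$ of $\det\rhobar$ with $\psi|_{I_p}=\epsilon^{k-1}\det\tau$.

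We write $R^\square(k,\tau,\rhobar)$ for the reduced $\OO$-flat ring of \cite{KisPST} which parametrizes the potentially semistable lifts of $\rhobar$ with Hodge--Tate weights $(0,k-1)$, type $\tau$ and determinant $\psi$. Since $p$ is odd, its isomorphism class does not depend on $\psi$. If $\rhobar$ has trivial endomorphisms, it is a power series ring over an unframed ring $R(k,\tau,\rhobar)$, which is zero or equidimensional of dimension $2$. Let $\maut(k,\tau,\rhobar)$ be the automorphic multiplicity of \cite{BM,KisFM}. The Breuil--M\'ezard conjecture is the following theorem of Kisin, Pa\v sk\=unas, Hu--Tan and Tung.

\begin{thm}[\cite{KisFM,Pas,HT,Tung}]\label{bm}
The Hilbert--Samuel multiplicity of the ring $R^\square(k,\tau,\rhobar)/\varpi$ is $\maut(k,\tau,\rhobar)$.
\end{thm}

Consequently $R(k,\tau,\rhobar)$ needs at least $\maut(k,\tau,\rhobar)$ generators as a module over $\OO[[x]]$, for any $x$ in its maximal ideal. Theorem \ref{bm} gives no upper bound, because multiplicities and cycles do not see embedded points. For $k=2$ and $\tau$ tame and nonscalar, the nonzero rings are $\OO[[x]]$ and $\OO[[X_1,X_2]]/(X_1X_2-p)$ by \cite[Ths.~6.22, 6.23]{Sav}, so the lower bound is attained.

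Call $\tau$ \emph{supercuspidal} if it extends to an irreducible representation of the Weil group. That extension is induced from the unramified quadratic extension of $\Qp$ if $\tau$ is reducible, and from a ramified one if $\tau$ is irreducible.

\begin{defn}\label{exc}
The pair $(\tau,\rhobar)$ is \emph{exceptional} if $\tau$ is irreducible and, for some $j$,
\[
\rhobar|_{I_p}\cong\omega^j\otimes\bigl(\omega_2^{(p+1)/2}\oplus\omega_2^{p(p+1)/2}\bigr).
\]
The condition on $\rhobar$ says that it is absolutely irreducible with projective image $(\Z/2)^2$.
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
Let $k\ge2$, let $\tau$ be supercuspidal, and suppose that $\rhobar$ has trivial endomorphisms. Put $R=R(k,\tau,\rhobar)$ and $\mu=\maut(k,\tau,\rhobar)$.
\begin{enumerate}
\item If $(\tau,\rhobar)$ is not exceptional, then $R$ is a free $\OO[[x]]$-module of rank $\mu$ for a suitable $x\in R$.
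\item If $(\tau,\rhobar)$ is exceptional, then $R\ne0$ and the largest submodule of finite length in $R/\varpi$ has length one. The least number of generators of $R$ over $\OO[[x]]$, as $x$ varies, is $\mu+1$.
\end{enumerate}
\end{thm}

For the underlying ring-theoretic statement no hypothesis on $\rhobar$ is needed. We count the zero ring as Cohen--Macaulay.

\begin{thm}\label{cm}
Let $k\ge2$, let $\tau$ be supercuspidal, and let $\rhobar$ be arbitrary. Then $R^\square(k,\tau,\rhobar)$ is Cohen--Macaulay if and only if $(\tau,\rhobar)$ is not exceptional.
\end{thm}

The exception already occurs among potentially Barsotti--Tate rings. For an example take $p=5$, $k=2$, a supercuspidal $\tau$ of conductor $5^3$ with trivial determinant, and $j=1$ in Definition \ref{exc}.

The closest earlier result is due to Hu and Pa\v sk\=unas \cite[Th.~1.1]{HP}. They prove that $R(k,\tau,\rhobar)$ is Cohen--Macaulay when $\tau$ is a nonscalar principal series type, provided that, if $p=3$, $\rhobar$ is not a twist of an extension of $1$ by $\omega$. Their proof uses the admissibility of a universal unitary completion, and they point out that this input fails for supercuspidal types. Their theorem and ours together give a statement which covers every nonscalar type.

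\begin{cor}\label{all}
Suppose that $p\ge5$, that $\tau$ is nonscalar, and that $\rhobar$ has trivial endomorphisms. Then $R(k,\tau,\rhobar)$ is free of rank $\maut(k,\tau,\rhobar)$ over $\OO[[x]]$ for some $x$ if and only if $(\tau,\rhobar)$ is not exceptional.
\end{cor}

The Cohen--Macaulay property is the local input which turns a theorem $R[1/p]=\T[1/p]$ into a theorem $R=\T$; see \cite[Sec.~1.1]{HP}. For $k=2$, $\tau$ tame and $p\ge5$, Theorem \ref{cm} is contained in the work of Le Hung, M\'ezard and Morra \cite{LMM}, who also treat unramified base fields. Crystalline rings which are not Cohen--Macaulay were found by Sander \cite{San}, for $\rhobar$ with scalar semisimplification. Unlike \cite{Sav} and \cite{LMM}, we do not obtain equations for our rings. We do not treat scalar types or $p=2$, and we use Theorem \ref{bm} and the modularity theorems related to it as inputs.

Our strategy is to produce a patched module which is both cyclic and maximal Cohen--Macaulay, as in \cite{Dia} and \cite[Sec.~7]{HP}. We patch coherent cohomology of modular curves and obtain cyclicity from $q$-expansions. This idea appears in \cite{CG}, and Bao \cite{Bao} has used it to study the Cohen--Macaulay property of crystalline deformation rings. What has to be proved in our setting is that the lattice of forms of type $\tau$ with integral $q$-expansion is the space of sections of a vector bundle with no $H^1$.

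Section \ref{igusa} classifies the stable lattices of exact differentials at a supersingular point and proves a vanishing theorem for the associated sheaves. The argument there is a variation on Tate's theta cycles (see \cite{Edi}). In Section \ref{bundles} we attach vector bundles to $\tau$ and show that their reductions are built from these sheaves. The exceptional case comes from a lattice of Euler characteristic zero which cannot be avoided. Section \ref{patch} contains the patching argument and the proofs of the results above.

\section{Lattices on the Igusa curve}\label{igusa}

By a \emph{tame level} we mean a group $\Gamma$ with $\Gamma_1(M)\subset\Gamma\subset\Gamma_0(M)\cap\Gamma_1(M_0)$, where $p\nmid M$ and $M_0\ge5$ divides $M$. Let $X$ be its compactified modular curve over $\OO$, in the model on which the cusp $\infty$ is rational. Let $\uom$ be the Hodge bundle, and let $s=(p-1)\deg\uom$ be the number of supersingular points of $X_{\Fb}$.

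We recall some facts from \cite[Secs.~4, 5]{Gro}. The Igusa curve $\Ig\to X_{\Fb}$ is obtained by extracting a $(p-1)$st root $a$ of the Hasse invariant. It has Galois group $\F_p^\times$, is totally ramified at the supersingular points, and is \'etale elsewhere. A form $f$ of weight $k$ is identified with the function $f/a^k$. For $c\in\Z/(p-1)$, a function on $\Ig$ has \emph{class} $c$ if it lies in the eigenspace which contains the forms of weight $-c$.

The Kodaira--Spencer image of $a^2$ is a differential $\vartheta$ with expansion $dq/q$. It is fixed by the Cartier operator. It has simple poles at the cusps, zeros of order $p$ at the supersingular points, and no other zeros or poles. The derivation $\theta f=df/\vartheta$ lowers the class by $2$ and satisfies $\theta^{p-1}=1-VU$, where $U$ and $V$ are the usual operators at $p$. We use this idempotent to identify functions modulo $p$th powers with $\ker U$.

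\subsection{The action of the stabilizer group}

The completed local ring of $X_{\Fb}$ at a supersingular point is the equicharacteristic deformation ring of the formal group of height two. Let $\Fb[[t]]$ be the completed local ring of $\Ig$. Let $G$ be the group of automorphisms of $\Fb[[t]]$ which lie over an automorphism coming from the automorphism group of this formal group. The construction of $\vartheta$ involves only $a$, the $p$-divisible group and its polarization, so $G$ acts on $\vartheta$ through a character with values in $\F_p^\times$.

The Teichm\"uller subgroup $\F_{p^2}^\times$ acts on the deformation ring through a quotient of order $p+1$. Hence $G$ contains a cyclic group $G_0$ of order $p^2-1$ acting faithfully on the tangent space. We take $t$ to be an eigenvector for $G_0$, and put $h=t^{p-1}$.

\begin{lemma}\label{gamma}
After rescaling $t$, we have $\vartheta=t^p(1+h^{p+1}+O(h^{2p+2}))\,dt$. There exist $\gamma\in G$ and $\alpha\in\Fb^\times$ such that $\gamma(t)=tw$ with $w\in\Fb[[h]]$ and
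\[
w=1+\alpha h-\alpha^ph^p+O(h^{p+1}),\qquad
\frac{d\gamma(t)}{dt}=w^{-p}\bigl(1+\alpha h^{p+2}+O(h^{p+3})\bigr).
\]
\end{lemma}

\begin{proof}
As $\vartheta$ is an eigenvector for $G_0$, it has the form $t^p(c_0+c_1h^{p+1}+O(h^{2p+2}))\,dt$. We may arrange that $c_0=1$. Invariance under the Cartier operator gives $c_1=c_0^p=1$.

The next step is a standard computation (cf.\ \cite{DH}). Choose a parameter $y$ of the deformation ring for which the universal $p$-typical law $\mathcal G$ has $[p](z)=yz^p+_{\mathcal G}z^{p^2}$. An automorphism $g$ of the special fibre lifts to an isomorphism $e_0z+_{\mathcal G}e_1z^p+_{\mathcal G}\cdots$ from $g^*\mathcal G$ to $\mathcal G$. This commutes with $[p]$, and the coefficients of $z^p$ and $z^{p^2}$ give
\[
g(y)=ye_0^{p-1},\qquad e_0+e_1g(y)^p=e_0^{p^2}+ye_1^p.
\]
Take $g$ with $e_0(0)=1$ and $e_1(0)\ne0$. Then $g(y)=y-e_1(0)^py^2+O(y^3)$. So $g$ has a lift $\gamma\in G$ with $\gamma(t)=tw$, where $w=1+\alpha h+\cdots\in\Fb[[h]]$ and $\alpha\ne0$.

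This $\gamma$ fixes the leading coefficient of $\vartheta$, and hence fixes $\vartheta$. Therefore
\[
w^p\,\frac{d\gamma(t)}{dt}
=\frac{1+h^{p+1}+O(h^{2p+2})}{1+h^{p+1}w^{p^2-1}+O(h^{2p+2})}
=1+\alpha h^{p+2}+O(h^{p+3}).
\]
In particular $w-h\,dw/dh=d\gamma(t)/dt=1-\alpha^ph^p+O(h^{p+1})$. This determines the coefficients of $h^2,\dots,h^p$ in $w$.
\end{proof}

Put $\EE=\Fb((t))/\Fb((t^p))$, which $d$ identifies with the space of exact differentials. Its part $\EE_c$ of class $c$ consists of the series with exponents $n\equiv c\pmod{p-1}$. The \emph{order} of a nonzero element of $\EE$ is the least exponent prime to $p$ that occurs in it. An element is \emph{homogeneous} if it is an eigenvector for $G_0$, that is, if its exponents are all congruent modulo $p^2-1$.

Every integer prime to $p$ is uniquely of the form
\[
[u,i]=pu+(p+1)i,\qquad u\in\Z,\quad 1\le i\le p-1.
\]
We call $u$ its \emph{height}, and in the symbol $[u,i]$ we always reduce $i$ modulo $p-1$ into this range. Note that $[u,i]\equiv u+2i\pmod{p-1}$, and that $[u,i]\le p-1$ if and only if $u+i\le0$. Among the integers prime to $p$ in a given residue class modulo $p^2-1$, the successor of $[u,i]$ is $[u+p+1,i-1]$.

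For $\nu\in\{1,p\}$, let $\partial_\nu$ be the part of $\gamma$ which shifts exponents by $\nu(p-1)$ modulo $p^2-1$. It is a linear combination of $G_0$-conjugates of $\gamma$, and so lies in $\Fb[G]$.

\begin{lemma}\label{orders}
Let $f\in\EE$ be homogeneous of order $[u,i]$.
\begin{enumerate}
\item $\theta f$ has order $[u,i-1]$.
\item $\partial_1f$ has order $[u+2,i-1]$.
\item $\partial_pf$ has order $[u+p-1,i]$ if $p\nmid u$. If $p\mid u$, it is zero or has larger order.
\end{enumerate}
\end{lemma}

\begin{proof}
The three operators preserve homogeneity, and within a residue class modulo $p^2-1$ exponents increase with their heights. So it is enough to treat $f=t^n$ with $n=[u,i]$.

We have $\theta t^n=nt^{n-p-1}(1-h^{p+1}+\cdots)$. The first term is nonzero in $\EE$ if $i\ne1$, and the second is if $i=1$. This gives (1).

By Lemma \ref{gamma},
\[
d(\gamma t^n)=w^{p(u+i-1)}\,w^{i-1}\bigl(1+\alpha h^{p+2}+O(h^{p+3})\bigr)\,d(t^n).
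\]
The coefficient of $h$ in the factor on the right is $(i-1)\alpha$. If $i=1$, the power of $w$ is a series in $h^p$, so the coefficient of $h^{p+2}$ is $\alpha$. Thus $\partial_1t^n$ has order $n+p-1$ if $i\ne1$, and $n+(p+2)(p-1)$ if $i=1$. This is (2). The coefficient of $h^p$ is $(u+i-1)\alpha^p-(i-1)\alpha^p=u\alpha^p$, which gives (3).
\end{proof}

\subsection{Stable lattices}

\begin{defn}
A \emph{lattice} in $\EE_c$ is a $G$-stable subspace $\Lambda$ whose orders are bounded below and which contains every element of $\EE_c$ of sufficiently large order. The elements of positive order form a lattice $\Lambda_c^+$. We put
\[
\delta(\Lambda)=\dim\Lambda/(\Lambda\cap\Lambda_c^+)-\dim\Lambda_c^+/(\Lambda\cap\Lambda_c^+).
\]
A lattice is \emph{symmetric} if it is stable under $\theta^{(p-1)/2}$.
\end{defn}

The map $[u,i]\mapsto[u+2,i-1]$ increases every integer to which it is applied. It has two orbits on the integers $n\equiv c\pmod{p-1}$ prime to $p$, and we call them \emph{strings}. Each string contains one integer of every height $u\equiv c\pmod2$. The two strings are exchanged by $[u,i]\mapsto[u,i-\frac{p-1}2]$, and hence also by $[u,i]\mapsto[u+p-1,i]$.

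\begin{lemma}\label{classify}
A lattice $\Lambda\subset\EE_c$ is topologically spanned by monomials. Their exponents are the members of the two strings from certain points $[u_1,i_1]$ and $[u_2,i_2]$ onwards. If $u_1\le u_2$, then $u_2\le u_1+p+1$, and $u_2\le u_1+p-1$ unless $p\mid u_1$. Moreover
\[
\delta(\Lambda)=-\tfrac12(u_1+u_2+p-1).
\]
\end{lemma}

\begin{proof}
The lattice is the sum of its $G_0$-eigenspaces. Let $f\in\Lambda$ be homogeneous of order $[u,i]$. Since $p$ does not divide both $u$ and $u+2$, one of $\partial_1\partial_pf$ and $\partial_p\partial_1f$ has order $[u+p+1,i-1]$. So an eigenspace of $\Lambda$ contains elements of every possible order from its least order onwards, and it therefore contains the corresponding monomials.

The description of the exponents now follows from Lemma \ref{orders}(2). The inequalities follow from Lemma \ref{orders}(3), applied at height $u_1$ or $u_1+2$. For $\Lambda_c^+$, with $c$ taken in $\{1,\dots,p-1\}$, the strings begin at $c=[-c,c]$ and $cp+p-1=[c-p+1,p-1]$. So the formula for $\delta$ holds for $\Lambda_c^+$. It then holds in general, since raising $u_1$ or $u_2$ by $2$ removes one monomial.
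\end{proof}

By Lemma \ref{orders}(1), a lattice is symmetric exactly when $u_1=u_2$. The symmetric lattices in $\EE_c$ therefore form a single chain:
\begin{equation}\label{chain}
\Lambda_c(u)=\langle\,t^n\in\EE_c:\ n\text{ has height}\ge u\,\rangle,\qquad u\equiv c\pmod2.
\end{equation}
Here $\delta(\Lambda_c(u))=u_0-u$, where $u_0=-(p-1)/2$. (We shall not need to know that every space \eqref{chain} is $G$-stable.)

\subsection{Cohomology}

A lattice is determined by its set of orders, so it makes sense at every supersingular point of every tame level. Let $\BB(\Lambda)$ be the sheaf of functions on $\Ig$ of class $c$, modulo $p$th powers, which are regular away from the supersingular points and lie in $\Lambda$ at each of them. We write $H^i(\Lambda)$ for its cohomology.

The sheaf $\BB(\Lambda_c^+)$ is the cokernel of the $p$th power map on the class $c$ part of $\OO_{\Ig}$, so it has Euler characteristic zero. Hence
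\begin{equation}\label{euler}
\dim H^0(\Lambda)-\dim H^1(\Lambda)=\delta(\Lambda)\,s.
\end{equation}
Put $\kappa=(p+3)/2$ and $S^0(\Gamma)=\{g\in S_\kappa(\Gamma,\Fb):Ug=0\}$.

\begin{prop}\label{vanish}
Let $\Lambda\subset\EE_c$ be a lattice.
\begin{enumerate}
\item If $\delta(\Lambda)<0$ then $H^0(\Lambda)=0$. If $\delta(\Lambda)>0$ then $H^1(\Lambda)=0$.
\item Suppose that $\Lambda$ is symmetric and $\delta(\Lambda)=0$. Then $c\equiv-\kappa-2j\pmod{p-1}$ has two solutions $j$ modulo $p-1$, and $H^0(\Lambda)=\theta^jS^0(\Gamma)$ for each of them. In particular $\dim H^0(\Lambda)<s$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f$ be a function, not a $p$th power, which is regular away from the supersingular points. Then $f$ has order at most $p-1$ at some supersingular point. Otherwise $df/\vartheta$ would be regular on $\Ig$ and vanish at the cusps, and so would be zero.

Suppose that $0\ne f\in H^0(\Lambda)$, and apply this remark to each $\theta^jf$. By Lemmas \ref{orders}(1) and \ref{classify}, for every $j\in\Z/(p-1)$ there is a $\nu\in\{1,2\}$ with $[u_\nu,i_\nu-j]\le p-1$. For a given $\nu$, this inequality holds for at most $\max(-u_\nu,0)$ values of $j$. Hence
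\[
\max(-u_1,0)+\max(-u_2,0)\ge p-1.
\]
Say $u_1\le u_2$. If $u_2\le0$, we get $\delta(\Lambda)\ge0$. If $u_2>0$, then $u_1\le1-p$, and Lemma \ref{classify} leaves only $(u_1,u_2)=(-p,1)$, for which $\delta(\Lambda)=0$. This proves the first half of (1).

The sheaf $\OO_{\Ig}/\OO_{\Ig}^p$ is its own Serre dual, by the pairing which applies the Cartier operator to $f\,dg$ \cite[Sec.~4.1]{Ray}. It follows that $H^1(\Lambda)$ is dual to $H^0(\Lambda^\perp)$, where $\Lambda^\perp\subset\EE_{-c}$ is the annihilator of $\Lambda$ under the $G$-invariant perfect pairing $\operatorname{Res}(f\,dg)$. Since $(\Lambda_c^+)^\perp=\Lambda_{-c}^+$, we have $\delta(\Lambda^\perp)=-\delta(\Lambda)$. This gives the second half of (1).

In (2) we have $\Lambda=\Lambda_c(u_0)$, so $c\equiv u_0\equiv\kappa\pmod2$ and there are two solutions $j$. Put $c'=(p-1)/2$. The proof of Lemma \ref{classify} shows that $\Lambda_{c'}(u_0)=\Lambda_{c'}^+$. If $f\in H^0(\Lambda_{c'}^+)$, then $\theta f$ vanishes at the cusps and has poles of order at most $p+1-c'=\kappa$, so $\theta f\in S^0(\Gamma)$. Conversely, if $g\in S^0(\Gamma)$, then $g=\theta f$ with $f=\theta^{p-2}g$, and $df=g\vartheta$ is holomorphic because $\kappa\le p$. Thus $\theta H^0(\Lambda_{c'}^+)=S^0(\Gamma)$. Since $\theta$ is bijective modulo $p$th powers and preserves heights, $H^0(\Lambda)=\theta^jS^0(\Gamma)$. Finally, $\dim S_\kappa(\Gamma,\Fb)<(\kappa-1)\deg\uom\le s$.
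\end{proof}

\section{Vector bundles for supercuspidal types}\label{bundles}

From now on $\tau$ is supercuspidal. Twisting by a character of finite order changes none of the assertions in the introduction, so we assume that $\tau$ has minimal conductor among its twists. That conductor is $p^{2m}$ with $m\ge1$ if $\tau$ is reducible, and $p^{2m-1}$ with $m\ge2$ if $\tau$ is irreducible.

\subsection{The generic fibre}

Let $\pi$ be a supercuspidal representation of $\GL_2(\Qp)$ in the inertial class attached to $\tau$. (According to one's normalizations this means $\tau$ or its dual. We make the choice for which Lemma \ref{newforms} holds as stated.) Let $\sigma$ be the representation of $K=\GL_2(\Z/p^m)$ on the vectors of $\pi$ fixed by $1+p^mM_2(\Z_p)$. It is irreducible. It occurs in an irreducible smooth representation if and only if that representation is an unramified twist of $\pi$, and it then occurs once. See \cite{Cas} and Henniart's appendix to \cite{BM}.

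In the Kirillov model, $\sigma$ contains the space $\sigma_0$ of functions on $p^{-m}\Z_p^\times/(1+p^m\Z_p)$. If $\tau$ is reducible then $\sigma=\sigma_0$, and we put $\sigma_1=0$. If $\tau$ is irreducible then $\sigma=\sigma_0\oplus\sigma_1$, where $\sigma_1$ is the space of functions on $p^{1-m}\Z_p^\times/(1+p^{m-1}\Z_p)$. This follows from the theory of new vectors for the twists $\pi\otimes\chi$, whose conductors are $\max(\operatorname{cond}\pi,(\operatorname{cond}\chi)^2)$.

Let $B\subset K$ be the upper triangular subgroup, $B_u$ its unipotent subgroup, and $D$ the subgroup of matrices $\operatorname{diag}(*,1)$. Each nonzero $\sigma_\nu$ is an irreducible representation of $B$, of dimension $r_\nu=(p-1)p^{m-1-\nu}$. Its restriction to $B_u$ is the sum of the characters of order $p^{m-\nu}$. Its $D$-invariants are spanned by a translate $v_\nu$ of the new vector. Put $r=\dim\sigma$ and
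\[
d=(k-1)r/(p-1).
\]
If $\tau$ is irreducible, then $d=(k-1)(p+1)p^{m-2}>r_1$. In that case also $\sigma\cong\sigma\otimes(\eta\circ\det)$, where $\eta$ is the Legendre symbol, because $\tau$ comes from a ramified quadratic extension.

Let $\mathrm{pr}:Y\to X_E$ be the $K$-cover classifying bases of the $p^m$-torsion, and define
\[
\FF_E=\Hom_K(\sigma,\mathrm{pr}_*\OO_Y)\otimes\uom^k,\qquad S(\Gamma)=H^0(X_E,\FF_E).
\]
The monodromy group at each cusp is conjugate to $B_u$. The characters of $B_u$ in $\sigma$ are nontrivial and closed under inversion. Hence all sections are cuspidal, and $\Hom_K(\sigma,\mathrm{pr}_*\OO_Y)$ has degree $-r/2$ times the number of cusps. Since $H^1(Y,\uom^k)=0$ and $\uom^2\cong\Omega^1_X(\mathrm{cusps})$, Riemann--Roch gives
\begin{equation}\label{dim}
\dim S(\Gamma)=\chi(\FF_E)=(k-1)r\deg\uom=ds.
\end{equation}

\subsection{Integral structures}

Let $\mathfrak X$ be the formal ordinary locus of $X$, cusps included. Let $\phi$ be its canonical lift of Frobenius \cite{Katz}, and let $\mathfrak I\to\mathfrak X$ be the \'etale Igusa cover with group $(\Z/p^m)^\times$.

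Over the generic fibre of $\mathfrak X$, the cover $Y$ is induced from the $B$-cover $Z$ of bases whose first vector generates the canonical subgroup. The quotient $Z/D$ classifies pairs $(A,P)$ in which $P\in A[p^m]$ generates the \'etale quotient. Passing to $A/\langle P\rangle$ identifies $Z/D$ with the generic fibre of $\mathfrak I$, mapped to $\mathfrak X$ through $\phi^m$. The \'etale isogeny $A\to A/\langle P\rangle$ identifies the two Hodge bundles. Averaging over the subgroup of $B_u$ of order $p^\nu$ becomes the operator $V^\nu U^\nu$.

Let $\VV$ be the line bundle on $\mathfrak X$ cut out of $\OO_{\mathfrak I}\otimes\uom^k$ by the central character of $\sigma$. Its sections are $p$-adic modular forms of weight $k$ with a fixed nebentypus at $p$. Its reduction over $\Fb$ is the sheaf of functions of class $c$ on the ordinary part of $\Ig$, where
\begin{equation}\label{class}
\omega^{-c-1}=\omega^{k-1}\,\overline{\det\tau}=\det\rhobar|_{I_p}.
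\end{equation}
Inside the vector bundle $\phi^m_*\VV$ put $\PP_0=\ker U$. Put $\PP_1=V(\ker U)$ if $\tau$ is irreducible, and $\PP_1=0$ otherwise. These are direct summands, cut out by the $\OO_{\mathfrak X}$-linear idempotents $1-VU$ and $VU-V^2U^2$.

Induce the central character of $\sigma$ from the diagonal torus to $B$, letting $D$ act trivially. Then $\sigma_\nu$ is the summand on which $B_u$ acts by characters of order $p^{m-\nu}$. By Frobenius reciprocity, evaluation at the vectors $v_\nu$ identifies $\FF_E$ with $(\PP_0\oplus\PP_1)[1/p]$ over the generic fibre of $\mathfrak X$. For a section $f$, write $f(v_0)=f_0$ and $f(v_1)=Vf_1$, so that $Uf_0=Uf_1=0$. If $\tau$ is reducible we put $f_1=0$.

\begin{lemma}\label{newforms}
The map $f\mapsto f_0$ identifies $S(\Gamma)$ with the span of the cusp forms of weight $k$ and tame level $\Gamma$ which are new at $p$ and have type $\tau$. If $\tau$ is irreducible, then $f_0\mapsto f_1$ is an automorphism of this space which commutes with the diamond operators and with $T_n$ for $p\nmid n$.
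\end{lemma}

\begin{proof}
After extending scalars, $S(\Gamma)$ is the sum of the spaces $\Hom_K(\sigma,\Pi_p)\otimes(\Pi^p)^\Gamma$, as $\Pi$ runs over the cuspidal representations of weight $k$. The first factor is a line if $\Pi_p$ is an unramified twist of $\pi$, and is zero otherwise. A nonzero element of this line carries each $v_\nu$ to a nonzero multiple of a translate of the new vector. So on each summand $f_0$ is the corresponding $p$-new form, and, if $\tau$ is irreducible, $f_1$ is a fixed nonzero multiple of $f_0$.
\end{proof}

We let Hecke operators act on $S(\Gamma)$ through $f_0$. For $b\in\Z$, let $\FF_b$ be the sheaf on $X$ of sections of $\FF_E$ for which $f_0$ and $\varpi^bf_1$ are integral at the generic point of the special fibre. It is coherent and reflexive on a regular surface, so it is a vector bundle. Its restriction to $\mathfrak X$ is $\PP_0\oplus\varpi^{-b}\PP_1$, and it is equivariant for the diamond operators. By the $q$-expansion principle,
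\[
L_b(\Gamma):=H^0(X,\FF_b)=\{f\in S(\Gamma):f_0,\ \varpi^bf_1\in\OO[[q]]\}.
\]
These lattices are Hecke-stable by Lemma \ref{newforms}. For $b\gg0$ they equal
\[
L(\Gamma)=\{f\in S(\Gamma):f_0\in\OO[[q]]\}.
\]

\subsection{Reduction modulo $\varpi$}

Let $\overline\FF_b$ be the pullback of $\FF_b$ to $X_{\Fb}$. The reductions of $f_0$ and $\varpi^bf_1$ give two maps from $\overline\FF_b$ to functions on $\Ig$ killed by $U$. Let $\QQ_b$ be the image of the first map. Let $\KK_b$ be its kernel, which we regard as a sheaf of functions by means of the second map.

A local section $f$ of $\FF_b$ reduces into $\KK_b$ exactly when $f/\varpi$ lies in $\FF_{b+1}$. So $f\mapsto\varpi^{b+1}f_1$ induces an isomorphism
\begin{equation}\label{step}
(\FF_{b+1}/\FF_b)\otimes\Fb\cong\KK_b.
\end{equation}
Thus the two maps give exact sequences
\begin{equation}\label{seq}
0\to\KK_b\to\overline\FF_b\to\QQ_b\to0,\qquad
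0\to\QQ_{b-1}\to\overline\FF_b\to\KK_{b-1}\to0.
\end{equation}
In particular $\KK_b\subset\KK_{b-1}$, $\QQ_{b-1}\subset\QQ_b$, and
\begin{equation}\label{glue}
\QQ_b/\QQ_{b-1}\cong\overline\FF_b/(\QQ_{b-1}\oplus\KK_b)\cong\KK_{b-1}/\KK_b.
\end{equation}
Below we suppress pushforwards along Frobenius, which do not affect cohomology.

\begin{lemma}\label{reduction}
There is a lattice $\Lambda_b'\subset\EE_c$ with $\QQ_b=\BB(\Lambda_b')$. If $\tau$ is irreducible, there is also a lattice $\Lambda_b\subset\EE_c$ with $\KK_b=\BB(\Lambda_b)$, and both lattices are symmetric. They do not depend on $\Gamma$. At a supersingular point, \eqref{glue} is an isomorphism
\[
\Lambda_b'/\Lambda_{b-1}'\cong(\Lambda_{b-1})^p/(\Lambda_b)^p
\]
which is $G$-equivariant and $\Fb[[h^{p^m}]]$-linear. Here $p$th powers are taken in $\Fb((t^p))/\Fb((t^{p^2}))$.
\end{lemma}

\begin{proof}
Away from the supersingular points the sheaves are as claimed, by the description of $\FF_b$ on $\mathfrak X$.

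Consider the completed stalk of $\FF_b$ at a supersingular point over $\Fb$. It consists of the sections of $\FF_E$ over the Lubin--Tate ring, with $p$ inverted, for which $f_0$ and $\varpi^bf_1$ are integral at the prime $(\varpi)$. The covers $Y$, $Z$, $\mathfrak I$, the bundle $\uom$ and the idempotents $V^\nu U^\nu$ are all functorial in the $p$-divisible group. So this stalk does not depend on the point or on $\Gamma$, and the automorphisms of the formal group act on it.

The map $f\mapsto f_0+V(\varpi^bf_1)$ embeds the reduction of this stalk in the class $c$ part of $\Fb((t))$. The local ring of $X_{\Fb}$ acts there through $\phi^m$, that is, as $\Fb[[h^{p^m}]]$. An automorphism of the formal group acts by a scalar times an element of $G$ lying over it, and $\F_p^\times\subset G$ acts by scalars. So the image is $G$-stable. The projections $\theta^{p-1}$ and $1-\theta^{p-1}$ onto the two components commute with $G$, since $G$ scales $\theta$ by elements of $\F_p^\times$. The stalks of $\QQ_b$ and $\KK_b$ are finitely generated of full rank in their components, so they are lattices. This proves everything but symmetry.

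Suppose that $\tau$ is irreducible. Choose $\iota\in\GL(\sigma)$ with $\iota g=\eta(\det g)g\iota$ for $g\in K$, and with $\iota^2=1$. It acts by a sign on each $B_u$-eigenline, and $\operatorname{diag}(z,1)$ changes this sign by $\eta(z)$. The Weil pairing provides a function $Y\to\{\pm1\}$ which transforms by $\eta\circ\det$. Combining the two gives an involution of $\FF_E$. On the $q$-expansion of each of $f_0$ and $f_1$, it acts by $\sum a_nq^n\mapsto\pm\sum\eta(n)a_nq^n$. It therefore preserves $\FF_b$, and induces $\pm\theta^{(p-1)/2}$ on $\QQ_b$ and on $\KK_b$.
\end{proof}

When $\tau$ is irreducible, put $\delta_b=\delta(\Lambda_b)$. This is a nonincreasing function of $b$. By \eqref{chain} we have $\delta_b\equiv\kappa+c\pmod2$. By \eqref{euler}, \eqref{dim} and \eqref{seq},
\begin{equation}\label{sum}
\delta(\Lambda_b')=d-\delta_b.
\end{equation}

\begin{lemma}\label{jumps}
Suppose that $\tau$ is irreducible.
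\begin{enumerate}
\item We have $\delta_b>0$ for $b\ll0$, and $\delta_b<0$ for $b\gg0$.
\item For every $b$ we have $\delta_{b-1}-\delta_b\le r_1$.
\item If $c\equiv\kappa\pmod2$, then $\delta_b=0$ for some $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Proposition \ref{vanish} and \eqref{euler}, a symmetric lattice $\Lambda$ with $\dim H^0(\Lambda)\ge ds$ has $\delta(\Lambda)\ge d$. For $b\ll0$, the condition on $f_0$ in the definition of $L_{b+1}(\Gamma)$ is implied by the condition on $f_1$. Then $L_{b+1}(\Gamma)/L_b(\Gamma)$ has dimension $ds$, and \eqref{step} gives $\delta_b\ge d$.

For $b\gg0$, the space $L(\Gamma)\otimes\Fb$ embeds in $H^0(\Lambda_b')$, so $\delta_b\le0$ by \eqref{sum}. This holds in every weight. Replacing $k$ by $k+p-1$ tensors the rank $r_1$ bundle $\KK_b$ with $\uom^{p-1}$, and so adds $r_1$ to $\delta_b$. Hence $\delta_b\le-r_1$ for $b\gg0$.

(2) Let $\Phi$ be the stalk of \eqref{glue} at a supersingular point. Its dimension is $\ell=\delta_{b-1}-\delta_b$. Multiplication by $h^{p^m}$ carries $\Lambda_c(u)$ onto $\Lambda_c(u+r_0)$, and $\Lambda_c(u)^p$ onto $\Lambda_c(u+r_1)^p$. Computing $\dim\Phi/h^{p^m}\Phi$ on both sides of Lemma \ref{reduction}, we find $\min(\ell,r_0)=\min(\ell,r_1)$. As $r_0>r_1$, this forces $\ell\le r_1$.

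(3) If not, then by (1) there is a $b$ with $\delta_{b-1}\ge2$ and $\delta_b\le-2$. That is, $\Lambda_{b-1}\supset\Lambda_c(u_0-2)$ and $\Lambda_b\subset\Lambda_c(u_0+2)$. Each description of $\Phi$ involves $\ell/2$ heights. Lemma \ref{orders}(2) shows that $\partial_1^{\ell/2-1}$ is nonzero on $\Lambda_b'/\Lambda_{b-1}'$. Since $p\cdot p(p-1)\equiv p-1\pmod{p^2-1}$, we have
\[
\partial_1(f^p)=(\partial_pf)^p.
\]
So $\partial_p^{\ell/2-1}$ is nonzero on $\Lambda_{b-1}/\Lambda_b$.

On the other hand, Lemma \ref{orders}(3) gives $\partial_p\Lambda_c(u)\subset\Lambda_c(u+2)$ for all $u$. It also gives $\partial_p\Lambda_c(u_0-2)\subset\Lambda_c(u_0+2)$: for $p\ge5$ because $p-1\ge4$, and for $p=3$ because $u_0-2=-3$ is divisible by $p$. Thus $\partial_p^{\ell/2-1}$ carries $\Lambda_{b-1}$ into $\Lambda_b$, a contradiction.
\end{proof}

If $\tau$ is irreducible, let $b$ be the least integer with $\delta_b\le0$. If $\tau$ is reducible, let $b=0$. Put $\FF=\FF_b$ and $L^\circ(\Gamma)=L_b(\Gamma)$.

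\begin{prop}\label{key}
For every tame level $\Gamma$ we have the following.
\begin{enumerate}
\item $H^1(X,\FF)=0$.
\item $L(\Gamma)/L^\circ(\Gamma)$ is killed by a power of $\varpi$ which does not depend on $\Gamma$.
\item $L(\Gamma)=L^\circ(\Gamma)$, unless $\tau$ is irreducible and $c\equiv\kappa\pmod2$. In that case there is a Hecke-equivariant isomorphism
\[
\bigl(L(\Gamma)/L^\circ(\Gamma)\bigr)[\varpi]\otimes\Fb\cong\theta^jS^0(\Gamma)
\]
for each of the two solutions of $c\equiv-\kappa-2j\pmod{p-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1) it suffices to show that $H^1(\overline\FF_b)=0$. If $\tau$ is reducible, then $L=L^\circ$ and $\overline\FF_b=\BB(\Lambda_b')$ with $\delta(\Lambda_b')=d>0$, so Proposition \ref{vanish} applies.

Suppose that $\tau$ is irreducible. We have $\delta_{b-1}>0$. By \eqref{sum} and Lemma \ref{jumps}(2), we also have $\delta(\Lambda_{b-1}')\ge d-r_1>0$. So both ends of the second sequence in \eqref{seq} have vanishing $H^1$, which proves (1).

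Choose $b'$ with $\delta_{b'}<0$. Then \eqref{step} and Proposition \ref{vanish}(1) show that $L=L_{b'}$, which gives (2). Finally $(L/L^\circ)[\varpi]=L_{b+1}/L_b$. By (1) and \eqref{step}, this becomes $H^0(\Lambda_b)$ over $\Fb$. If $c\not\equiv\kappa\pmod2$, then $\delta_b$ is odd and hence negative. Otherwise $\delta_b=0$ by Lemma \ref{jumps}(3). Now (3) follows from Proposition \ref{vanish}.
\end{proof}

\section{Patching}\label{patch}

Until Section \ref{rings} we assume that $\rhobar$ is semisimple. We abbreviate $R^\square=R^\square(k,\tau,\rhobar)$.

\subsection{A global representation}

\begin{lemma}\label{global}
There is an odd representation $\rbar:G_\Q\to\GL_2(\F)$, with image of order prime to $p$ and prime-to-$p$ conductor $N$, such that
\begin{itemize}
\item $\rbar|_{G_{\Qp}}\cong\rhobar$, and $\rbar|_{G_{\Q(\zeta_p)}}$ is absolutely irreducible;
\item at each prime dividing $N$, the representation $\rbar$ is the sum of an unramified character and a tamely ramified character;
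\item $N$ has a prime factor $\ell_1\ge5$ with $\ell_1\not\equiv1\pmod p$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a prime $\ell_0\equiv3\pmod4$, different from $p$, such that $p$ splits in $F=\Q(\sqrt{-\ell_0})$ if $\rhobar$ is reducible and is inert otherwise. Then $\rhobar$ is induced from a character $\chi_p:(F\otimes\Qp)^\times\to\Fb^\times$. Choose a prime $\ell_1\ge5$ which splits in $F$, with $\ell_1\not\equiv0,1\pmod p$. Let $\chi_1$ be the quadratic residue character at one prime $\lambda_1$ above $\ell_1$.

Let $n$ be the order of $\chi_p\chi_1$ on the finitely generated group $W=\OO_F[1/p]^\times$. By the Grunwald--Wang theorem, an element of $W$ which is not an $n$th power fails to be a $2n$th power modulo infinitely many primes of degree one. Apply this to representatives of the finite group $W/W^{2n}$. We obtain an ideal $\mathfrak a$ such that every element of $W$ congruent to $1$ modulo $\mathfrak a$ is an $n$th power. We may take $\mathfrak a$ to be a product of split primes with distinct residue characteristics not dividing $p\ell_1$.

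There is then a character $\chi_{\mathfrak a}$ of $(\OO_F/\mathfrak a)^\times$ such that $\chi_p\chi_1\chi_{\mathfrak a}$ is trivial on $W$. This product extends to an idele class character $\chi$ with values in $\Fb^\times$, unramified outside $p\lambda_1\mathfrak a$. Let $\rbar$ be the induction of $\chi$. The character $\chi$ is ramified at $\lambda_1$ and its conjugate is not, so the two differ on $G_{F(\zeta_p)}$. As $F\not\subset\Q(\zeta_p)$, the restriction $\rbar|_{G_{\Q(\zeta_p)}}$ is absolutely irreducible. The other properties are clear from the construction.
\end{proof}

We take $\psi$ to be the global lift of $\det\rbar$ which equals $\epsilon^{k-1}\det\tau$ on $I_p$ and has order prime to $p$ on the other inertia groups. A lift of $\rbar$ is \emph{minimal} at $\ell\mid N$ if inertia at $\ell$ acts through a group of order prime to $p$. This condition defines a formally smooth component of the local lifting ring.

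Let $\Gamma\subset\Gamma_0(N)$ be the preimage of the Sylow $p$-subgroup of $(\Z/N)^\times$. It lies in $\Gamma_1(\ell_1)$, so it is a tame level.

For $n\ge1$ choose sets $Q_n$ of Taylor--Wiles primes congruent to $1$ modulo $p^n$, as in \cite[Prop.~3.2.5]{KisMod}, and put $Q_0=\emptyset$. Let $\Delta_n$ be the largest $p$-power quotient of $\prod_{\ell\in Q_n}(\Z/\ell)^\times$. Let $\Gamma^{(n)}$ be the kernel of $\Gamma\cap\Gamma_0(\prod_{\ell\in Q_n}\ell)\to\Delta_n$. Consider the algebra generated by the diamond operators and the Hecke operators of index prime to $p$. Let $\mm_n$ be its maximal ideal determined by $\rbar$, by the unramified characters at the primes dividing $N$, and by a choice of Frobenius eigenvalue at each prime of $Q_n$. Let $\T_n$ be the image of the localized algebra acting on $S(\Gamma^{(n)})_{\mm_n}$.

Let $R_n$ be the universal ring for deformations of $\rbar$ which have determinant $\psi$, are unramified outside $NpQ_n$, are minimal at the primes dividing $N$, and factor through $R^\square$ at $p$. Twist the Galois representation over $\T_n$ by the inverse square root of the diamond character of $\Delta_n$. By local-global compatibility this gives the usual surjection $R_n\to\T_n$, through which $\OO[\Delta_n]$ acts. Define
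\[
M_n=\Hom_\OO\bigl(L^\circ(\Gamma^{(n)})_{\mm_n},\OO\bigr),\qquad C_n=M_n/R_n\,a_1,
\]
where $a_1\in M_n$ sends $f$ to the coefficient of $q$ in $f_0$. Since $Uf_0=0$, the pairing $(T,f)\mapsto a_1(Tf)$ identifies $L(\Gamma^{(n)})_{\mm_n}$ with $\Hom_\OO(\T_n,\OO)$. Hence $C_n$ is the Pontryagin dual of $\bigl(L(\Gamma^{(n)})/L^\circ(\Gamma^{(n)})\bigr)_{\mm_n}$.

\begin{lemma}\label{free}
The module $M_n$ is free over $\OO[\Delta_n]$.
\end{lemma}

\begin{proof}
The group $\Delta_n$ acts freely on the modular curve of level $\Gamma^{(n)}$, cusps included, and $\FF$ is equivariant. A \v Cech complex for a cover by invariant affine opens is therefore a bounded complex of flat $\OO[\Delta_n]$-modules. By Proposition \ref{key}(1) it has cohomology only in degree zero. So $L^\circ(\Gamma^{(n)})$ is finite and flat, hence free. The same then holds for its direct summands and their duals.
\end{proof}

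\begin{lemma}\label{coker}
If $(\tau,\rhobar)$ is not exceptional, then $C_n=0$. Suppose that it is exceptional. Then $C_n$ is a nonzero cyclic $R_n$-module, killed by a power of $\varpi$ independent of $n$. Moreover $C_n/\varpi$ is killed by the maximal ideal of the universal deformation ring $R^{\mathrm{univ}}$ of $\rhobar$ with determinant $\psi$.
\end{lemma}

\begin{proof}
Suppose that $C_n\ne0$. By Proposition \ref{key}(3), $\tau$ is irreducible and some twist $\rbar\otimes\omega^{-j}$ comes from a mod $p$ eigenform of weight $\kappa$ with $a_p=0$. Since $2\le\kappa\le p$, Fontaine's theorem \cite[Th.~2.6]{Edi} gives $\rhobar|_{I_p}\cong\omega^j\otimes(\omega_2^{\kappa-1}\oplus\omega_2^{p(\kappa-1)})$. So $(\tau,\rhobar)$ is exceptional.

Conversely, suppose that $(\tau,\rhobar)$ is exceptional, with $j$ as in Definition \ref{exc}. Then $c\equiv-\kappa-2j\pmod{p-1}$ by \eqref{class}. The representation $\rbar\otimes\omega^{-j}$ has Serre weight $\kappa$ and conductor $N$, so it comes from an eigenform in $S_\kappa(\Gamma,\Fb)$ \cite{Edi,KW}. This form has $a_p=0$, because $\rhobar$ is irreducible. After stabilizing it at $Q_n$, Proposition \ref{key}(3) shows that $C_n\ne0$.

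The bound on the exponent of $C_n$ is Proposition \ref{key}(2). The module $C_n/\varpi$ is dual to a Hecke-stable space of $q$-expansions killed by $U$. It is therefore generated by the first Fourier coefficient, and $C_n$ is cyclic.

For the last assertion, use Proposition \ref{key}(3) for both $j$ and $j'=j+(p-1)/2$. Cusp forms of weight $\kappa$ and level $\Gamma^{(n)}$ lift to characteristic zero, where their Galois representations are crystalline at $p$. So $R^{\mathrm{univ}}/\varpi$ acts on $C_n/\varpi$ through the special fibres of both crystalline deformation rings, with Hodge--Tate weights $(j,j+\kappa-1)$ and $(j',j'+\kappa-1)$. By Fontaine--Laffaille theory each of these special fibres is a formally smooth curve.

The corresponding Serre weights are $\operatorname{Sym}^{(p-1)/2}\otimes\det^j$ and $\operatorname{Sym}^{(p-1)/2}\otimes\det^{j'}$. They are the two constituents of the reduction of the principal series type attached to $\tau'=\tilde\omega^j\oplus\tilde\omega^{j'}$, where $\tilde\omega$ is the Teichm\"uller lift of $\omega$. By the version of Theorem \ref{bm} for cycles \cite{EG14,Tung}, the sum of our two curves is the cycle of $R(2,\tau',\rhobar)/\varpi$. By \cite[Th.~6.22(3)]{Sav}, this ring is $\F[[X_1,X_2]]/(X_1X_2)$. So the curves are the two axes, and they meet in the reduced closed point.
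\end{proof}

In particular, in the exceptional case $M_0\ne0$, and hence $R^\square\ne0$.

\subsection{The patched module}

\begin{prop}\label{patched}
Suppose that $R^\square\ne0$. There exist a power series ring $R_\infty$ over $R^\square$, a maximal Cohen--Macaulay $R_\infty$-module $M_\infty$, and an exact sequence
\begin{equation}\label{final}
0\to R_\infty\to M_\infty\to C_\infty\to0.
\end{equation}
If $(\tau,\rhobar)$ is not exceptional, then $C_\infty=0$. Otherwise $C_\infty$ is nonzero, cyclic and killed by a power of $\varpi$, and $C_\infty/\varpi$ is killed by the maximal ideal of $R(k,\tau,\rhobar)$.
\end{prop}

\begin{proof}
Fix an irreducible component of $\operatorname{Spec}R^\square$. By \cite[Th.~1.1.1]{EGPZ}, an odd representation which is absolutely irreducible on $G_{\Q(\zeta_p)}$, and has image of order prime to $p$, has a lift with determinant $\psi$ which is unramified outside $Np$ and lies on any prescribed local components at the primes dividing $Np$. (See also \cite[Prop.~8.4]{HP}.) So $\rbar$ has a lift which is minimal at the primes dividing $N$ and lies on our component at $p$. By \cite{KisFM,Tung}, every odd lift of $\rbar$ which is finitely ramified and potentially semistable with distinct Hodge--Tate weights is modular up to twist. Our lift has Hodge--Tate weights $(0,k-1)$ and prime-to-$p$ conductor $N$, so it gives a point of $\operatorname{Spec}\T_0[1/p]$.

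No form congruent to $\rbar$ is special at a Taylor--Wiles prime. Hence the $\Delta_n$-coinvariants of $M_n$ form a $\T_0$-lattice in a free $\T_0[1/p]$-module of rank one. There are finitely many such lattices up to isomorphism, so we may assume that this one is independent of $n\ge1$.

Now add framing variables at the primes dividing $Np$, and patch the modules $M_n$ as in the proof of \cite[Prop.~3.3.1]{KisMod}, including the element $a_1$ in the patching data. The local rings away from $p$ are formally smooth, so the patched ring $R_\infty$ is a power series ring over $R^\square$. By Lemma \ref{free}, the patched module $M_\infty$ is finite free over a power series ring of dimension $\dim R_\infty$ which acts through $R_\infty$. So $M_\infty$ is maximal Cohen--Macaulay, and its support is a union of irreducible components.

By the first paragraph, this support meets every component of $\operatorname{Spec}R_\infty[1/p]$. That scheme is regular, because all lifts of type $\tau$ are potentially crystalline \cite[Th.~3.3.8]{KisPST}. So the support is everything. Since $R_\infty$ is reduced, $M_\infty$ is faithful.

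Put $C_\infty=M_\infty/R_\infty a_1$. Modulo any power of the maximal ideal of $R_\infty$, it agrees with the framed version of some $C_n$. So it inherits the properties listed in Lemma \ref{coker}. In particular $a_1$ generates $M_\infty[1/p]$. An element of $R_\infty$ which kills $a_1$ therefore kills $M_\infty$, and so is zero.
\end{proof}

\subsection{Deformation rings}\label{rings}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{cm}]
If $\rhobar$ is semisimple and $(\tau,\rhobar)$ is not exceptional, then either $R^\square=0$ or $R_\infty\cong M_\infty$. In both cases $R^\square$ is Cohen--Macaulay.

Suppose that $\rhobar$ is not semisimple and $R^\square\ne0$. Let $\mathcal X$ be the special fibre of the Emerton--Gee stack of potentially crystalline representations of weight $k$ and type $\tau$ \cite[Sec.~4.8]{EG23}. It is an algebraic stack of finite type over $\F$. The lifting ring without fixed determinant, reduced modulo $\varpi$, is a versal ring to $\mathcal X$ at $\rhobar$. As $p$ is odd, this is a power series ring in one variable over $R^\square/\varpi$. So $R^\square$ is Cohen--Macaulay if and only if $\rhobar$ lies in the Cohen--Macaulay locus of $\mathcal X$, which is open. The semisimplification of $\rhobar$ lies in the closure of $\rhobar$ \cite[Th.~6.6.3]{EG23}. It is reducible, so it lies in this locus by the case already treated. Hence $\rhobar$ does too.

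Finally, suppose that $(\tau,\rhobar)$ is exceptional. Put $R=R(k,\tau,\rhobar)$. Then $R_\infty$ is a power series ring over $R$, and $\mathfrak p=\mm_RR_\infty$ is a prime of height $2$. Let $\mathfrak q$ be a minimal prime of the support of $C_\infty$. Proposition \ref{patched} gives $\mathfrak q\supset\mathfrak p$. So $(M_\infty)_{\mathfrak q}$ has depth at least $2$, while $(C_\infty)_{\mathfrak q}$ is nonzero of finite length. From \eqref{final} we get
\[
1=\depth(R_\infty)_{\mathfrak q}=\depth R+\operatorname{ht}(\mathfrak q/\mathfrak p).
\]
Since $R$ is $\OO$-flat, it follows that $\mathfrak q=\mathfrak p$ and $\depth R=1<\dim R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{all}]
We may assume that $R\ne0$. Let $J$ be the largest submodule of finite length in the one-dimensional ring $R/\varpi$. For a parameter $x$ of $R/\varpi$ we have
\[
\dim_\F R/(\varpi,x)=e(x;R/\varpi)+\dim_\F J/xJ.
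\]
The left side is the number of generators of $R$ over $\OO[[x]]$. By Theorem \ref{bm}, the multiplicity $e(x;R/\varpi)$ is at least $\mu$. Equality holds when $x$ generates a reduction of the maximal ideal, and such an $x$ exists once $\F$ is large enough.

If $(\tau,\rhobar)$ is not exceptional, then $R$ is Cohen--Macaulay by Theorem \ref{cm}. So $J=0$, and $R$ is free of rank $\mu$ over $\OO[[x]]$ for this $x$.

In the exceptional case it remains to show that $J$ has length one. Keep the notation of the previous proof, and put $C=(C_\infty)_{\mathfrak p}$. This is a nonzero module of finite length, and $C/\varpi$ is cyclic and killed by $\mathfrak p$. So $C/\varpi$ has length one, and hence so does $C[\varpi]$. Reducing \eqref{final} modulo $\varpi$ gives an exact sequence
\[
0\to C[\varpi]\to(R_\infty/\varpi)_{\mathfrak p}\to(M_\infty/\varpi)_{\mathfrak p},
\]
whose last term has depth one. So $C[\varpi]$ is the largest submodule of finite length in $(R_\infty/\varpi)_{\mathfrak p}$. That submodule is $J\otimes_R(R_\infty)_{\mathfrak p}$, which has the same length as $J$. This proves Theorem \ref{main}.

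A nonscalar type which is not supercuspidal is a principal series type, and belongs to no exceptional pair. For such a type and $p\ge5$, the ring $R$ is Cohen--Macaulay by \cite[Th.~1.1]{HP}, and the same argument applies. This proves Corollary \ref{all}.
\end{proof}

\end{document}
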